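\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand\eps{\varepsilon}
\newcommand\IH{\operatorname{IH}}
\newcommand\IC{\operatorname{IC}}
\newcommand\dist{\operatorname{dist}}
\newcommand\R{\mathbb R}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cR{\mathcal R}
\newcommand\cV{\mathcal V}
\newcommand\cZ{\mathcal Z}
\newcommand\bM{\overline{\mathcal M}}
\newcommand\bB{\overline B}

\begin{document}

\title[Small eigenvalues and intersection cohomology]{Small eigenvalues and intersection cohomology for degenerations to stratified spaces}
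\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hodge Laplacian, twisted by any flat bundle, on a closed manifold that degenerates or collapses to a stratified space of arbitrary depth as $\eps\to0$. No Witt, acyclicity or spectral gap condition is imposed. As the perversity moves along a line, the intersection cohomology of the total space forms a persistence module. We prove that, up to logarithmic factors, the eigenvalues that decay like a power of $\eps$ are exactly the numbers $\eps^{2(a-b)}$, where $(b,a)$ runs over the bounded bars of this module. For the signature operator, their signs add up to the signature of the total space. This extends theorems of Mazzeo--Melrose, Dai and Forman from fiber bundles to singular degenerations, and it gives the rate of growth of analytic torsion and of relative determinants.
\end{abstract}

\maketitle
\tableofcontents

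\section*{Introduction}

When the metric on a closed manifold degenerates, the kernel of the Hodge Laplacian keeps its dimension, but positive eigenvalues can tend to zero. These small eigenvalues must be understood before one can take the limit of a spectral invariant: analytic torsion involves their logarithms and the eta invariant involves their signs. For the adiabatic limit of a fiber bundle, in which the fibers shrink by a factor $\eps$, they are governed by topology. By the work of Mazzeo and Melrose \cite{MM}, Dai \cite{Dai} and Forman \cite{Forman}, the differential $d_{r+1}$ of the Leray spectral sequence accounts for the eigenvalues of order $\eps^{2r}$. Dai also computed the sum of their signs, which was later identified with an $L^2$-signature \cite{CD}.

Less is known when the limit is singular. For isolated conic singularities, Ann\'e and Takahashi \cite{AT} found the limit spectrum and the number of small eigenvalues. Mazzeo \cite{Mazzeo} introduced the framework of resolution blowups, in which a stratified space is smoothed out by rescaled quasi-asymptotically conical spaces. Uniform elliptic estimates for certain resolutions of orbifolds are developed in \cite{Majewski}. Lott \cite{Lott} gave a lower bound for the number of small eigenvalues when a manifold collapses onto its quotient by a group action, and the scalar Laplacian on degenerating K\"ahler manifolds is studied in \cite{Cao}.

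Albin, Rochon and Sher \cite{ARS} obtained their Cheeger--M\"uller theorem for wedge singularities from the family
\begin{equation}\label{wedge}
 g_\eps=dx^2+(x^2+\eps^2)\kappa+\phi^*g_Y,
\end{equation}
which pinches the fibers of a fibered hypersurface $\phi:H\to Y$. They exclude small eigenvalues by assuming that the flat bundle is acyclic on the fibers, with a large spectral gap. They point to two further problems: allowing small eigenvalues, and treating stratified spaces of higher depth.

In the present paper, we compute the orders of the small eigenvalues for limits of any depth and for any flat bundle $F$. We work with \textbf{stratified degenerations} $(M^n,g_\eps)$, $0<\eps\le1$, see Definition~\ref{def}. The total space $\cM=M\times(0,1]$ of such a family is compactified to a space $\bM=\cM\sqcup X$ by adding a stratified space $X$ at $\eps=0$. Near a point of a stratum $Y$ of $X$, the metric $g_\eps$ is uniformly equivalent to
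\[
 g_Y+\eps^{2/\nu_Y}g_B,\qquad \nu_Y>0,
\]
where the cross-sections at infinity of the complete manifold $B$ form a stratified degeneration of smaller depth. This class contains adiabatic limits, the family \eqref{wedge} and its analogues in any depth, smoothings of normal crossings, and collapses along the orbits of compact groups.

Consider the line of perversities
\begin{equation}\label{perv}
 p_s(Y)=\tfrac12(n-\dim Y)+\nu_Y\,s,\qquad s\in\R.
\end{equation}
Let $\IH^*_s$ be the intersection cohomology of $\bM$ with coefficients in $F$, obtained by discarding local cohomology in degrees above $p_s(Y)$ along $Y$. It vanishes for $s\ll0$ and equals $H^*(M;F)$ for $s\gg0$, and there are natural maps $\IH^k_s\to\IH^k_{s'}$ for $s<s'$. So it has a barcode. A bar $(b,a)$, with $b<a\le\infty$, stands for a class that appears at $s=b$ and dies at $s=a$.

For positive functions of $\eps$, we write $f\approx f'$ if, for some $N$ and all small $\eps$, the ratio $f/f'$ lies between $|\log\eps|^{-N}$ and $|\log\eps|^{N}$.

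\begin{Theorem}\label{main}
Let $(M,g_\eps,F)$ be a stratified degeneration. Let $(b_1,a_1),\dots,(b_q,a_q)$ be the bounded bars of $\IH^k_\bullet$, listed by decreasing length. Let $\lambda_1(\eps)\le\lambda_2(\eps)\le\cdots$ be the eigenvalues of the Hodge Laplacian on exact $k$-forms with values in $F$. Then there are constants $C,N$ such that the following holds for small $\eps$.
\begin{enumerate}
\item $\lambda_j(\eps)\approx\eps^{2(a_j-b_j)}$ for $j\le q$, whereas $\lambda_{q+1}(\eps)\ge|\log\eps|^{-N}$.
\item The harmonic representative of a nonzero class $c\in H^k(M;F)$ has $L^2$-norm $\approx\eps^{-b}$, where $b$ is the infimum of the $s$ for which $c$ comes from $\IH^k_s$.
\item For every $\Lambda\ge1$, at most $C\Lambda^N$ eigenvalues are less than $\Lambda$.
\end{enumerate}
\end{Theorem}

When all the $\nu_Y$ are equal to $1$, the perversities \eqref{perv} are, up to a shift, those of Kashiwara's self-dual t-structure \cite{Kashiwara}, whose truncations are indexed by half-integers. In this case the theorem identifies the spectral sequence that replaces Leray's.

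\begin{Corollary}\label{leray}
Suppose that $\nu_Y=1$ for all $Y$ and that $\bM$ is the mapping cylinder of a map $\pi:M\to X$. Filter $R\pi_*F$ by its truncations for the self-dual t-structure, and let $d_r$ be the differential of the resulting spectral sequence that lowers the index by $r/2$. Then the exponents in Theorem~\ref{main}(1) are positive integers, and the number of eigenvalues $\approx\eps^r$ on exact $k$-forms is the rank of $d_r$ into total degree $k$. In particular, the first positive eigenvalue on forms is bounded below by a power of $1/|\log\eps|$ if and only if this spectral sequence degenerates.
\end{Corollary}

Next suppose that $M$ is oriented, that $n=4l-1$, and that the metric on $F$ is parallel and independent of $\eps$. On exact $2l$-forms, the Hodge Laplacian is the square of $d*$. For $s<0$ close to $0$, the kernel of $\IH^{2l}_s\to H^{2l}(M;F)$ carries an intersection form, see \S\ref{signs}. We denote its signature by $\operatorname{sign}(\bM;F)$.

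\begin{Theorem}\label{sign}
Let $q$ be the number of bounded bars of $\IH^{2l}_\bullet$, and let $\mu_1,\dots,\mu_q$ be the $q$ eigenvalues of $d*$ on exact $2l$-forms that are closest to zero. For small $\eps$,
\[
 \sum_{j=1}^q\operatorname{sgn}\mu_j=\operatorname{sign}(\bM;F).
\]
\end{Theorem}

Finally, we obtain the growth of determinants. Let $T=\prod_k(\det\Delta_k)^{(-1)^{k+1}k/2}$ be the analytic torsion, and let $T_{>1}$ be the same product with the eigenvalues in $(0,1]$ left out. Let $\chi_a$ be the jump of the Euler characteristic of $\IH^*_s$ at $s=a$. Let $l_k(F)$ be the total length of the bounded bars in degrees $k$ and $k+1$.

\begin{Corollary}\label{det}
If $n$ is odd, then
\[
 T\approx\eps^{-\sum(-1)^kb},\qquad T_{>1}\approx\eps^{-\sum_a a\chi_a},
\]
where the first sum is over the unbounded bars $(b,\infty)$ of all degrees $k$. For any $n$, if $F$ and $F'$ are isomorphic as flat Euclidean bundles near each point of $\bM$, then
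\[
 \det\Delta_k^F\big/\det\Delta_k^{F'}\approx\eps^{2l_k(F)-2l_k(F')}.
\]
\end{Corollary}

\begin{Remark}
Logarithms cannot be avoided. If \eqref{wedge} pinches the equator of $S^n$ to a point and $n\ge3$, there is a bar $(1-\frac n2,0)$ in degree one. It gives the familiar eigenvalue $\eps^{n-2}$ of the dumbbell. For $n=2$ this bar disappears, and the eigenvalue has order $1/|\log\eps|$. We do not determine the logarithmic factors in general.
\end{Remark}

\begin{Remark}
Our hypotheses are unchanged when $g_\eps$ is replaced by a uniformly equivalent family, so they do not force the rest of the spectrum to converge. We do not construct a uniform expansion of the heat kernel as in \cite{ARS}.
\end{Remark}

Our strategy is to treat all values of $\eps$ at once. We put the metric $(d\eps/\eps)^2+g_\eps$ on $\cM$ and show that its $L^2$-cohomology with weight $\eps^s$ is $\IH^*_s$. This is a variant of Cheeger's computation on cones \cite{Cheeger}; see \cite{HM,Bei,KR} for other weighted versions. The main step is then to go back from the total space to a single value of $\eps$, by comparing primitives along a chain of nearby weights. This is in the spirit of Perron's criterion for exponential dichotomy \cite{Coppel}. The idea that a barcode can govern small eigenvalues is due to Le Peutrec, Nier and Viterbo \cite{LNV}, who treat the Witten Laplacian and the sublevel sets of its potential.

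In \S\ref{s1} we define stratified degenerations and their barcodes. The weighted $L^2$-cohomology of the total space is computed in \S\ref{s2}. It is used in \S\ref{s3} to construct a finite dimensional model of the de Rham complex, and in \S\ref{s4} to bound the number of eigenvalues. The results above are deduced in \S\ref{s5}.

\numberwithin{equation}{section}

\section{Stratified degenerations}\label{s1}

\subsection{Definition}

Throughout, $t=-\log\eps$, and $\asymp$ denotes equivalence up to uniform constants. Complexes of $L^2$-forms are given their maximal domain.

A \textbf{family} consists of a closed $n$-manifold $M$, a real flat bundle $F$, and metrics $g_\eps$ on $M$ and $g^F_\eps$ on $F$ that depend smoothly on $\eps\in(0,1]$ and satisfy
\begin{equation}\label{tame}
 g_{\eps'}\le Ce^{C|t-t'|}g_\eps,\qquad g^F_{\eps'}\le Ce^{C|t-t'|}g^F_\eps.
\end{equation}
Its total space is $\cM=M\times(0,1]$, with the metric $G=dt^2+g_\eps$. A stratified degeneration will be a family together with the following data:
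\begin{itemize}
\item a metrizable compactification $\bM=\cM\sqcup X$, to which $\eps$ extends continuously by zero;
\item a finite partition of $X$ into connected manifolds $Y$, called strata, each with an exponent $\nu_Y>0$.
\end{itemize}
The conditions on these data are given by induction on the depth. The empty family has depth $-1$.

A \textbf{bubble} of depth at most $e$ and exponent $\nu$ is a Riemannian manifold $(B,g_B)$ without boundary, with a flat Euclidean bundle and a proper smooth function $\rho:B\to[\frac12,\infty)$. We require $\{\rho\ge1\}$, with its bundle, to be the total space $\cZ=Z\times(0,1]_\delta$ of a stratified degeneration of depth at most $e-1$, with
\[
 \delta=\rho^{-\nu},\qquad g_B\asymp\rho^2G_{\cZ}.
\]
In particular, $|d\rho|$ is bounded. If $Z$ is empty, then $B$ is closed. We write $\overline\cZ=\cZ\sqcup L$ and $\bB=B\sqcup L$. For some $r_0\le\frac12$, form the cone
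\[
 C(\bB)=\big([0,r_0)_r\times\bB\big)\big/\big(\{0\}\times\bB\big),
\]
and put $\ell=r/\rho$. The zero set of $\ell$ is the cone over $L$.

\begin{definition}\label{def}
The data above form a \textbf{stratified degeneration} of depth at most $e$ if every point of every stratum $Y$ has a neighborhood in $\bM$ homeomorphic to $U\times C(\bB)$. Here $U\subset\R^{\dim Y}$ is an open ball, $B$ is a bubble of depth at most $e$ and exponent $\nu_Y$, and the following conditions hold.
\begin{enumerate}
\item The stratum $Y$ corresponds to $\{r=0\}$. For each stratum $Y'$ of $L$, the set $U\times(0,r_0)\times Y'$ is open in a stratum with the same exponent as $Y'$.
\item We have $\eps=\ell^{\nu_Y}$. On $\{\eps>0\}$ the homeomorphism is a diffeomorphism, and
\begin{equation}\label{model}
 G\asymp du^2+(d\ell/\ell)^2+\ell^2g_B.
\end{equation}
\item On $\{\eps>0\}$, the bundle $F$ is isomorphic to the pull-back of the flat bundle of $B$, and the two bundle metrics are uniformly equivalent.
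\end{enumerate}
\end{definition}

Since $dr=r\,d\ell/\ell+\ell\,d\rho$ is bounded for $G$, there are partitions of unity on $\bM$ that are smooth on $\cM$ and have bounded differentials.

\subsection{Examples}

\emph{Adiabatic limits.} For a fiber bundle $\pi:M\to Y$ and a metric $g$ on $M$, take $g_\eps=\pi^*g_Y+\eps^2g$. The depth is $0$, the bubble is the fiber, and $\nu_Y=1$.

\emph{Wedge surgeries of any depth.} Resolve a compact smoothly stratified pseudomanifold to a manifold with corners \cite{ALMP}, and double it successively across its boundary hypersurfaces. We get a closed manifold $M$, on which a product-type iterated wedge metric gives a semidefinite tensor $g_{\mathrm w}$. Put $g_\eps=g_{\mathrm w}+\eps^2g$. Near a singular stratum, $M$ is a union of pieces $U\times(-1,1)_x\times Z$, where $Z$ is the doubled resolution of the link, and
\[
 g_\eps\asymp du^2+dx^2+x^2g_{\mathrm w,Z}+\eps^2g_Z.
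\]
The substitution $x=\eps\xi$ gives \eqref{model} with $\nu_Y=1$, $B=\R_\xi\times Z$, and $\rho=|\xi|$ for $|\xi|\ge1$. The end of $B$ consists of two copies of the same construction for the link. In depth one, this is the family \eqref{wedge} up to uniform equivalence.

\emph{Level sets.} Let $f$ be a real function on a closed Riemannian manifold which, near each zero, is a product of linear forms in suitable coordinates. Give $M=f^{-1}(\eps)$ the induced metric, after multiplying $f$ by a large constant. Patching local Euler fields gives a smooth vector field with flow multiplying $f$ by $e^{-t}$, and this yields \eqref{tame}. If $f=P(v)$ in the variables transverse to a stratum $Y$, then $B=\{P=1\}$ and $\nu_Y=\deg P$.

\emph{Group actions.} Let a compact Lie group $K$ act by isometries of $(M,g)$, and let the vector fields $\xi_i$ come from a basis of its Lie algebra. Put $g_\eps^{-1}=g^{-1}+\eps^{-2}\sum\xi_i\otimes\xi_i$. By the slice theorem, this is a stratified degeneration to $M/K$ with $\nu_Y=1$. Its bubbles are the spaces $K\times_{K_x}W$, where $W$ is the orthogonal complement of the fixed vectors in the slice at $x$.

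\subsection{The barcode}

Let $\Sigma$ be the discrete set of all $s$ for which some $p_s(Y)$ is an integer. For $s\notin\Sigma$, consider complexes of sheaves $\cA$ on $\bM$ that restrict to $F$ on $\cM$ and satisfy, at every point $x$ of every stratum $Y$,
\begin{equation}\label{axioms}
\begin{aligned}
 &H^k(\cA)_x=0 &&\text{for } k>p_s(Y),\\
 &H^k(\cA)_x\xrightarrow{\ \sim\ }\varinjlim_{O\ni x}\mathbb H^k(O\setminus Y;\cA) &&\text{for } k<p_s(Y).
\end{aligned}
\end{equation}
We use the following standard facts, see \cite[\S\S1.4, 2.1]{BBD} and \cite{GM}. In the derived category there is exactly one such complex, the Deligne sheaf $\IC_s$. It is constructible, so $\IH_s^*=\mathbb H^*(\bM;\IC_s)$ is finite dimensional. If $s\le s'$, then a morphism of local systems on $\cM$ extends uniquely to a morphism from the Deligne sheaf of the first, for $p_s$, to that of the second, for $p_{s'}$. The existence and uniqueness statements also hold for local systems of infinite rank.

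Let $j:\cM\to\bM$ be the inclusion. For $s\ll0$ we have $\IC_s=j_!F$, so $\IH_s^*=H^*_c(M\times(0,1];F)=0$. For $s\gg0$ we have $\IC_s=Rj_*F$, so $\IH^*_s=H^*(M;F)$. Thus $\IH^k_\bullet$ amounts to a finite sequence of linear maps between finite dimensional spaces. It is a direct sum of pieces that are equal to $\R$, with identity maps, on an interval $(b,a)$, and are zero elsewhere. These intervals are the \textbf{bars}. We fix such a decomposition and a generator of each piece. This gives each $\IH^k_s$ a basis, and hence a norm.

\section{Weighted $L^2$-cohomology of the total space}\label{s2}

Let $\cC_s$ be the complex of $F$-valued forms on $(\cM,G)$ with norm $\|\omega\|_s=\|\eps^s\omega\|_{L^2}$. For $s<s'$, we have $\cC_s\subset\cC_{s'}$ and $\|\cdot\|_{s'}\le\|\cdot\|_s$.

\begin{theorem}\label{L2}
For $s\notin\Sigma$ there are isomorphisms $H^*(\cC_s)\cong\IH^*_s$, compatible with increasing $s$. For $s$ in a bounded set, the following holds with $D=C\dist(s,\Sigma)^{-N}$.
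\begin{enumerate}
\item Every class $c$ has a representative of norm at most $D|c|$.
\item The class of a closed form $\omega$ has norm at most $D\|\omega\|_s$.
\item Every exact form $\omega$ has a primitive of norm at most $D\|\omega\|_s$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to a local statement}

Let $\cA_s$ be the complex of sheaves on $\bM$ consisting of the forms $\omega$ such that $\eps^s\omega$ and $\eps^sd\omega$ are square integrable near each point. It is fine, and its complex of global sections is $\cC_s$.

To keep track of constants, let $J$ be a bounded open interval disjoint from $\Sigma$. Call a function on $J$ \textbf{moderate} if it is $O(\dist(s,\partial J)^{-N})$ for some $N$; no continuity is required. Let $\cR$ be the space of moderate functions. Let $\cA_J$ be the fine complex of sheaves consisting of the families $(\omega_s)_{s\in J}$ for which the $L^2$-norms of $\eps^s\omega_s$ and $\eps^sd\omega_s$ on some neighborhood of each point are moderate. By the $L^2$ Poincar\'e lemma, $\cA_s$ and $\cA_J$ are resolutions of $F$ and $F\otimes\cR$ over $\cM$.

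\begin{proposition}\label{local}
For $s\in J$, both $\cA_s$ and $\cA_J$ satisfy \eqref{axioms}.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{L2}]
By the proposition and the uniqueness statements, $\cA_s\cong\IC_s$ and $\cA_J\cong\IC_s\otimes\cR$. These isomorphisms are compatible with the inclusions $\cA_s\to\cA_{s'}$ and with the evaluation maps $\cA_J\to\cA_s$. As $\bM$ is compact, the cohomology of the complex of moderate families is $\IH^*_s\otimes\cR$.

Consequently, a fixed class has a moderate family of representatives, and a moderate family of closed forms has a moderate family of classes. A moderate family of exact forms has class zero at each $s$, so it has a moderate family of primitives. Apply the last two statements to forms $\omega_s$ of norm one that come within a factor $2$ of the best constants in (2) and (3). These constants are finite, because finite dimensional cohomology implies that $d$ has closed range. We conclude that they are moderate. It remains to let $J$ run over finitely many components of $\R\setminus\Sigma$.
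\end{proof}

\subsection{The model problem at a stratum}

We prove Proposition~\ref{local} by induction on the depth. Fix a chart $U\times C(\bB)$ along $Y$, and put
\[
 m=\dim B=n-\dim Y,\qquad \nu=\nu_Y,\qquad \sigma=p_s(Y)=\tfrac m2+\nu s\notin\mathbb Z.
\]
Let $\cB_s$ be the $L^2$ complex of $(B,\rho^{-2}g_B)$ with weight $\rho^{-\nu s}$. Its norm on $k$-forms is $\|\rho^{k-\sigma}\gamma\|_{L^2(g_B)}$. On $\{\rho\ge1\}$ it is the complex $\cC_s$ of $\cZ$, and the set $\Sigma$ of $\cZ$ is contained in that of $\cM$. By induction, the proof of Theorem~\ref{L2} applies on the compact space $\bB$. Hence
\begin{equation}\label{range}
 \text{$d$ has closed range in $\cB_s$, with a bound for primitives that is moderate in $s$.}
\end{equation}

The Poincar\'e lemma on a ball has an $L^2$-bounded homotopy, so we may drop the factor $U$. We are left with
\[
 \cN=\{(\ell,y)\in(0,\infty)\times B:\ r=\ell\rho(y)<r_1\},
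\]
for $r_1$ arbitrarily small. Write a $k$-form on $\cN$ as $\omega=\alpha+\frac{d\ell}\ell\wedge\beta$, where $\alpha$ and $\beta$ are forms on $B$ depending on $\ell$. By \eqref{model},
\begin{equation}\label{norm}
 \|\omega\|_s^2\asymp\int_{\cN}\Big(\ell^{2(\sigma-k)}|\alpha|^2_{g_B}+\ell^{2(\sigma-k+1)}|\beta|^2_{g_B}\Big)\,\frac{d\ell}\ell\,d\mathrm{vol}_B.
\end{equation}

Choose a smooth function $\chi(r)$ equal to $1$ for $r\le r_1/2$ and to $0$ near $r_1$. Averaging with respect to $-\chi'(r)\,dr$, define
\[
 A\omega=\text{the average of }\omega|_{\{\ell=r/\rho\}},\qquad
 K\omega=\text{the average of }\int_{r/\rho}^{\ell}\beta\,\frac{d\ell'}{\ell'}.
\]
If $\pi_B:\cN\to B$ is the projection, then $A$ commutes with $d$, and in the sense of currents
\begin{equation}\label{homotopy}
 A\pi_B^*=1,\qquad 1-\pi_B^*A=dK+Kd.
\end{equation}
Where $r$ is bounded away from zero, the metric is equivalent to $dr^2+\rho^{-2}g_B$ and the weight is equivalent to $\rho^{-\nu s}$. So $A$ is bounded with values in $\cB_s$, and by \eqref{homotopy} it identifies the cohomology of the punctured neighborhood with $H^*(\cB_s)$.

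We also need two estimates on all of $\cN$. Integrating \eqref{norm} in $\ell$ shows that $\pi_B^*$ is bounded on forms of degree less than $\sigma$. Hardy's inequality on each line $\{y=\text{const}\}$ shows that $K$ is bounded on $k$-forms if $k-1<\sigma$. Both bounds are $O(\dist(\sigma,\mathbb Z)^{-1})$. Now let $\omega$ be a closed $k$-form on $\cN$ of finite norm.

\medskip\noindent\textbf{The case $k<\sigma$.} If $A\omega=d\gamma$ in $\cB_s$, then
\begin{equation}\label{primitive}
 \omega=d(\pi_B^*\gamma+K\omega),
\end{equation}
and this primitive has finite norm. Together with $A\pi_B^*=1$, this shows that $A$ is an isomorphism on $H^k$.

\medskip\noindent\textbf{The case $k-1<\sigma<k$.} The primitive in \eqref{primitive} still has finite norm. To see that $\omega$ is exact, it therefore suffices to show that $A\omega$ is exact. By \eqref{range}, it is enough to prove that $\int_BA\omega\wedge\psi=0$ whenever $\psi$ is a closed $(m-k)$-form with $\rho^{\sigma-k}\psi\in L^2(g_B)$. Here $\psi$ takes values in $F^\vee$, the dual of $F$ twisted by the orientation bundle.

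Let $\chi_1$ be a fixed smooth function of $\ell/\ell_1$, equal to $0$ for $\ell\le\ell_1$ and to $1$ for $\ell\ge2\ell_1$. Then $\chi\chi_1$ has compact support in $\cN$, so
\[
 \int_\cN\chi_1\,d\chi\wedge\omega\wedge\pi_B^*\psi=-\int_\cN\chi\,d\chi_1\wedge\alpha\wedge\pi_B^*\psi.
\]
As $\ell_1\to0$, the left side tends to $\pm\int_BA\omega\wedge\psi$. Since $k>\sigma$ and $\ell\rho<1$, we have $\rho^{k-\sigma}\le\ell^{\sigma-k}$ on $\cN$. By Cauchy--Schwarz and \eqref{norm}, the right side is bounded by a constant times the norm of $\omega$ on $\{\ell_1\le\ell\le2\ell_1\}$. This tends to zero.

\medskip\noindent\textbf{The case $k-1>\sigma$.} By Hardy's inequality, $K_0\omega=\int_0^\ell\beta\,d\ell'/\ell'$ has norm at most $C(k-1-\sigma)^{-1}\|\omega\|_s$. The closed current $\omega-dK_0\omega$ has no $d\ell$ component, so it does not depend on $\ell$. By \eqref{norm}, both $\alpha$ and $K_0\omega$ tend to zero in $L^2_{\mathrm{loc}}(B)$ along a sequence $\ell\to0$. Hence $\omega=dK_0\omega$.

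\medskip
This proves \eqref{axioms} for $\cA_s$. All the bounds used, including \eqref{range}, are moderate in $s$. The same formulas therefore prove \eqref{axioms} for $\cA_J$. \qed

\section{Uniform construction of a finite dimensional model}\label{s3}

Define a complex $V$ as follows. Each bar $(b,a)$ in degree $k$ contributes a basis vector $f$ of degree $k$ and weight $w(f)=b$. If $a<\infty$, it also contributes a basis vector $e$ of degree $k-1$ and weight $w(e)=a$. The differential is given by $de=f$ and $df=0$.

Given a small $\eta>0$, let $V_t$ be $V$ with the inner product for which this basis is orthogonal and $|v|_t=e^{(w(v)+\eta)t}$. The nonzero singular values of $d$ on $V_t$ are the numbers $\eps^{a-b}$. Let $\Omega_t$ be the $L^2$ de Rham complex of $(M,g_\eps,F)$. In this section, $A\lesssim A'$ means $A\le C\eta^{-N}A'$, with $C$ and $N$ independent of $\eta$ and $t$.

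\begin{theorem}\label{fd}
For each small $\eta$, there is a chain map $\iota$ from $V$ to forms on $\cM$, written $\iota v=\iota_tv+dt\wedge\jmath_tv$, with the following properties.
\begin{enumerate}
\item The maps $\iota_t,\jmath_t:V_t\to\Omega_t$ are smooth in $t$ and have norm $\lesssim1$. The form $\iota f$ lies in $\cC_{b+\eta}$ and represents the generator of its bar.
\item For each $t$, there is a chain map $R_t:\Omega_t\to V_t$, and there are homotopies from $\iota_tR_t$ and $R_t\iota_t$ to the identity, all of norm $\lesssim e^{4\eta t}$.
\end{enumerate}
\end{theorem}

The proof takes three steps.

\subsection*{Step 1: The map $\iota$}

By Theorem~\ref{L2}, the generator of a bar $(b,a)$ has a representative $\iota f\in\cC_{b+\eta}$ of norm $\lesssim1$. If $a<\infty$, this form is exact in $\cC_{a+\eta}$, where it has a primitive $\iota e$ of norm $\lesssim1$.

Now average all these forms over the translations $t\mapsto t+\tau$, against one smooth probability density supported in $0<\tau<1$. By \eqref{tame}, this operation is a bounded chain map on each $\cC_s$ and is homotopic to the identity. The averaged forms are smooth in $t$, and Cauchy--Schwarz gives the bounds in (1).

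\subsection*{Step 2: The mapping cone on the total space}

Let $\cV_s$ be the complex of $V$-valued forms on $[0,\infty)_t$, with squared norm $\int e^{-2st}|\phi(t)|_t^2\,dt$. The formula $I(\varphi\otimes v)=\varphi\wedge\iota v$ defines a chain map $I:\cV_s\to\cC_s$ of norm $\lesssim1$. Its mapping cone is
\[
 \cK_s=\cC_s\oplus\cV_s[1],\qquad D(\omega,\phi)=(d\omega+I\phi,-d\phi).
\]

\begin{lemma}\label{cone}
If $s$ lies in a fixed bounded interval and $\dist(s,\Sigma)\ge2\eta$, then every closed element of $\cK_s$ of norm one has a primitive of norm $\lesssim1$.
\end{lemma}

\begin{proof}
On the half-line with weight $e^{ct}$, $c\ne0$, Hardy's inequality gives every one-form of norm one a primitive of norm at most $1/|c|$. The constants have finite norm exactly when $c<0$. Apply this first to the coefficients of the vectors $e$, and then to those of the vectors $f$. It shows that a closed $\phi\in\cV_s$ can be written as $v+d\psi$, with the norms of $v$ and $\psi$ being $\lesssim\|\phi\|_s$. Here $v$ is a closed element of the subcomplex $V_{<s}$ spanned by the basis vectors of weight less than $s$.

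The cohomology of $V_{<s}$ has one generator for each bar containing $s$. So $\iota:V_{<s}\to\cC_s$ is an isomorphism on cohomology.

Let $(\omega,\phi)$ be closed, and write $\phi=v+d\psi$. Then $\iota v$ is exact. Hence $v$ is exact in $V_{<s}$, and we may absorb it into $d\psi$. Adding $D(0,\psi)$, we reduce to $\phi=0$, in which case $\omega$ is closed. By Theorem~\ref{L2}, $\omega=\iota v'+d\zeta$, where $v'\in V_{<s}$ is closed and both $v'$ and $\zeta$ have norm $\lesssim1$. Thus $(\omega,0)=D(\zeta,v')$.
\end{proof}

\subsection*{Step 3: Restriction to a slice}

Let $K_t=\Omega_t\oplus V_t[1]$ be the mapping cone of $\iota_t$. Since $\iota$ is a chain map, $\partial_t\iota_t=d\jmath_t+\jmath_td$. It follows that
\begin{equation}\label{transport}
 (\alpha,v)\longmapsto\Big(\alpha-\int_{t_0}^t\jmath_\tau v\,d\tau,\ v\Big)
\end{equation}
is an isomorphism of complexes $K_{t_0}\to K_t$. By \eqref{tame}, it and its inverse have norm $\lesssim e^{C_1|t-t_0|}$, where $C_1$ does not depend on $\eta$.

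Fix $S>C_1$ with $\pm S\notin\Sigma$. Choose weights
\[
 -S=s_0<s_1<\dots<s_P=S,\qquad s_i-s_{i-1}\le4\eta,\qquad P=O(1/\eta),
\]
all at distance at least $2\eta$ from $\Sigma$.

Take a closed element of $K_{t_0}$ of norm one, and let $\kappa(t)$ be its image under \eqref{transport}. Viewed on the total space, $\kappa$ satisfies $D\kappa=0$. Let $\chi$ be a fixed smooth function of $t-t_0$, equal to $0$ for $t\le t_0$ and to $1$ for $t\ge t_0+1$. The closed element $D(\chi\kappa)$ is supported in $[t_0,t_0+1]$. It has primitives $\gamma_i\in\cK_{s_i}$ with
\[
 \|\gamma_i\|_{s_i}\lesssim e^{-s_it_0}.
\]
For $0<i<P$ these are given by Lemma~\ref{cone}. At the two ends we choose
\[
 \gamma_0=(\chi-1)\kappa,\qquad\gamma_P=\chi\kappa,
\]
which satisfy the same bound because $S>C_1$.

Each difference $\gamma_i-\gamma_{i-1}$ is closed in $\cK_{s_i}$, with norm $\lesssim e^{-s_{i-1}t_0}$. By Lemma~\ref{cone} again, it equals $D\zeta_i$, with $\|\zeta_i\|_{s_i}\lesssim e^{-s_{i-1}t_0}$. Therefore
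\[
 \kappa=\gamma_P-\gamma_0=D\zeta,\qquad\zeta=\sum_i\zeta_i,
\]
and the unweighted norm of $\zeta$ on $[t_0,t_0+1]$ is $\lesssim e^{4\eta t_0}$. Restrict this equation to a suitable $t\in[t_0,t_0+1]$, and return to $t_0$ using \eqref{transport}. We find that $\kappa(t_0)$ has a primitive in $K_{t_0}$ of norm $\lesssim e^{4\eta t_0}$.

So $K_t$ is acyclic. Projecting orthogonally onto the closed elements and then taking the smallest primitive defines a contraction $h=(h_{ij})$ of $K_t$, of norm $\lesssim e^{4\eta t}$. The identity $Dh+hD=1$ gives
\[
 dh_{21}=h_{21}d,\qquad 1-\iota_th_{21}=dh_{11}+h_{11}d,\qquad h_{21}\iota_t-1=dh_{22}+h_{22}d.
\]
Taking $R_t=h_{21}$ completes the proof of Theorem~\ref{fd}. \qed

\section{Uniform bounds on the number of eigenvalues}\label{s4}

We now prove Theorem~\ref{main}(3), for all $\eps\in(0,1]$, by induction on the depth. Let $\theta>0$ be small. We say that a statement holds for \textbf{most} forms if it holds on a linear subspace of codimension at most $C\theta^{-N}$, with $C$ and $N$ independent of $\eps$ and $\theta$. Write $\|u\|_d=\|u\|+\|du\|$.

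\begin{proposition}\label{pairing}
For most $F$-valued forms $u$, and most $F^\vee$-valued forms $u'$ of complementary degree,
\begin{equation}\label{small}
 \Big|\int_Mu\wedge u'\Big|\le C\theta\,\|u\|_d\,\|u'\|_d.
\end{equation}
\end{proposition}

This implies the bound on the number of eigenvalues. Indeed, let $u\ne0$ lie in the span of the eigenforms with eigenvalue at most $\Lambda$, and let $u'=*u$. Then \eqref{small} gives $1\le4C\theta\Lambda$, which is false for $\theta=(8C\Lambda)^{-1}$. So this span has dimension $O(\Lambda^N)$.

\begin{proof}
We begin with two observations.

First, suppose that the number of eigenvalues of a de Rham complex is polynomially bounded. Then for any fixed $N'$, spectral theory gives an operator $h$ such that
\begin{equation}\label{h}
 \|h\|\le\theta^{N'},\qquad u=dhu+hdu\quad\text{for most }u.
\end{equation}
This property persists when the norms are changed by a factor bounded by a fixed power of $1/\theta$.

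Second, if $u=dhu+hdu$ near the support of a compactly supported form $u'$, then Stokes' theorem gives $|\int u\wedge u'|\le\|h\|\,\|u\|_d\,\|u'\|_d$.

By \eqref{tame} and Weyl's law for $g_1$, these observations prove \eqref{small} when $\eps$ is larger than any given power of $\theta$. We may therefore assume that $\eps$ is smaller than a high power of $\theta$.

Using a partition of unity, assume that $u$ and $u'$ are supported in a chart, with metric $du^2+\ell^2g_B$. Embed $U$ in a flat torus $\mathbb T$, and split the forms into Fourier modes. On the frequencies above $1/\theta$, the operator $d_{\mathbb T}^*\Delta_{\mathbb T}^{-1}$ is a contraction of the complex of norm at most $\theta$. So these frequencies satisfy \eqref{small}. There are $O(\theta^{-\dim U})$ other modes, and $\|d_{\mathbb T}\|\le1/\theta$ on them. After replacing $\theta$ by $\theta^3$, it is thus enough to prove \eqref{small} on $(B,\ell^2g_B)$, for forms compactly supported in $\{r<r_0\}$. We normalize $\|u\|_d=\|u'\|_d=1$.

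Choose $\gamma\in(0,1)$ such that $s\notin\Sigma$ whenever $p_s(Y)\in\gamma+\mathbb Z$. Apply \eqref{range} with $\sigma=\deg u+\gamma$. It gives a form $w$, depending linearly on $u$, with
\[
 dw=du,\qquad\|r^{-\gamma}w\|\le C\|r^{1-\gamma}du\|\le C.
\]
The constant does not depend on $\ell$, because the two weighted norms scale in the same way. The form $z=u-w$ is closed. Define $w'$ and $z'$ from $u'$ in the same manner.

Put $r_*=\theta^{1/\gamma}$. Let $\chi(r)$ be equal to $1$ for $r\le r_*/2$ and to $0$ for $r\ge r_*$, with $|d\chi|\le C/r_*$. On the support of $\chi$, the forms $w$ and $w'$ have norm $O(\theta)$. Hence
\begin{equation}\label{split}
 \int u\wedge u'=\int\chi\,z\wedge z'+\int u\wedge(1-\chi)u'+O(\theta).
\end{equation}

Since $\eps$ is small, the shell $W=\{r_*/4\le r\le r_0\}$ lies in $\{\rho\ge1\}$. It is diffeomorphic to $[0,1]\times Z$. By \eqref{tame} for $Z$, its metric differs from a product $dx^2+g_\delta$ by a factor bounded by a power of $1/\theta$, and likewise for the bundle metric. By induction, the number of eigenvalues of this product, with absolute boundary conditions, is polynomially bounded, uniformly in $\delta$. So \eqref{h} holds on $W$, and we choose $N'$ so that $\theta^{N'}\le\theta r_*$. The second integral on the right of \eqref{split} is then $O(\theta)$ for most $u$.

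For most $u$ we also have $z=dhz$ on $W$. Then $\chi z+d\chi\wedge hz$ is closed and has compact support. For most $u'$, the form $z'$ is exact on $B$, because $H^*(B;F^\vee)$ is finite dimensional. For such $u$ and $u'$,
\[
 \int\chi\,z\wedge z'=-\int d\chi\wedge hz\wedge z'=O(\theta).
\]
When $B$ is closed, the same argument applies with $\chi=1$ and $W$ empty. This starts the induction.
\end{proof}

\section{Small eigenvalues, signatures and determinants}\label{s5}

\subsection{The orders of the small eigenvalues}

We compare spectra by the argument of Gromov and Shubin \cite{GS}.

\begin{lemma}\label{compare}
Let $\iota:E\to E'$ and $R:E'\to E$ be chain maps between Hilbert complexes with discrete spectrum, and suppose that $1-R\iota=dh+hd$. Assume that $\iota$, $R$ and $h$ have norm at most $\Lambda$. Let $\lambda_j$ and $\lambda'_j$ be the eigenvalues of the two Laplacians on exact elements of degree $k$, taken to be $\infty$ if they do not exist. If $\sqrt{\lambda_j}\le1/(2\Lambda)$, then $\lambda'_j\le4\Lambda^4\lambda_j$.
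\end{lemma}

\begin{proof}
There is a $j$-dimensional space of elements $u$ of degree $k-1$, orthogonal to $\ker d$, with $\|du\|\le\sqrt{\lambda_j}\|u\|$. For such $u$,
\[
 \Lambda\dist(\iota u,\ker d)\ge\dist(R\iota u,\ker d)\ge\|u\|-\|hdu\|\ge\tfrac12\|u\|.
\]
Also $\|d\iota u\|\le\Lambda\sqrt{\lambda_j}\|u\|$. The min-max principle gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For large $t$, apply Theorem~\ref{fd} with $\eta=1/t$. We obtain a homotopy equivalence between $V_t$ and $\Omega_t$ in which all maps have norm at most $\Lambda=t^N$.

The eigenvalues of $V_t$ on exact elements of degree $k$ are the $q$ numbers $\eps^{2(a_j-b_j)}$. Applying Lemma~\ref{compare} in both directions gives $\lambda_j(\eps)\approx\eps^{2(a_j-b_j)}$ for $j\le q$. Since $V_t$ has no further eigenvalue, the lemma also gives $\sqrt{\lambda_{q+1}(\eps)}>1/(2\Lambda)$. This proves (1).

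On cohomology with its quotient norms, $\iota_t$ and $R_t$ are mutually inverse and have norm at most $\Lambda$. The vectors $f$ of the unbounded bars form an orthogonal basis of $H^*(V_t)$, with norms $\asymp\eps^{-b}$. Their images under $\iota_t$ are the fixed generators of these bars in $H^*(M;F)$. This proves (2). Part (3) was proved in \S\ref{s4}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{leray}]
Let $\mathcal G$ be the cone of $\IC_s\to Rj_*F$. It is supported on $X$. If $i_Y$ is the inclusion of a stratum in $\bM$, then $i_Y^!Rj_*F=0$, so $i_Y^!\mathcal G=i_Y^!\IC_s[1]$. By \eqref{axioms}, this complex has cohomology only in degrees above $p_s(Y)$, while $i_Y^*\IC_s$ has cohomology only in degrees below $p_s(Y)$. Restricting to $X$, we obtain a triangle
\[
 \IC_s|_X\longrightarrow R\pi_*F\longrightarrow\mathcal G.
\]
Since $p_s(Y)=(s+\frac n2)-\frac12\dim Y$, this is the truncation triangle of index $s+\frac n2$ for the self-dual t-structure. Moreover $\IH^*_s=\mathbb H^*(X;\IC_s|_X)$, because $H^*_c(\cM;F)=0$. So $\IH^*_\bullet$ is the persistence module of the filtration by truncations. Its bars of length $r/2$ in degree $k$ are counted by the rank of $d_r$ into degree $k$.
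\end{proof}

\subsection{The signs}\label{signs}

Assume the hypotheses of Theorem~\ref{sign}, and orient $\cM$ by $dt$ followed by the orientation of $M$. Take $s<0$ close to $0$. Classes in the kernel of $\IH^{2l}_s\to H^{2l}(M;F)$ have representatives in $\cC_s$ that vanish near $t=0$. The \textbf{intersection form} is $\int_\cM\omega\wedge\omega'$, evaluated on such representatives. The integral converges because $s<0$. It depends only on the classes, by Stokes' theorem with a cut-off in $t$.

\begin{proof}[Proof of Theorem~\ref{sign}]
On exact $2l$-forms on $M$, consider the symmetric form $Q(\alpha,d\beta)=\int_M\alpha\wedge\beta$. It is diagonal in an orthonormal eigenbasis of $d*$, with entries $1/\mu$. We must find its signature on the range of $\Pi$, the projection onto the first $q$ eigenforms.

We use Theorem~\ref{fd} with a small fixed $\eta$. Below, $c>0$ and the constants in $O(\eta)$ do not depend on $\eta$. Let $f_j=de_j$ belong to the bar $(b_j,a_j)$, and put
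\[
 \alpha_j=e^{-(a_j+b_j)t/2}\iota_tf_j.
\]
These forms have norm $O(e^{-ct})$. By Theorem~\ref{main}, $Q$ has norm at most $t^N$ on $\ker\Pi$. So the matrices $Q(\alpha_i,\alpha_j)$ and $Q(\Pi\alpha_i,\Pi\alpha_j)$ differ by $O(e^{-ct})$.

For $v$ in the span of the $f_j$, write $\iota_tv=\Pi\iota_tv+d\beta$, with $\|\beta\|\le Ct^N|v|_t$. Applying $R_t$ gives $v=R_t\Pi\iota_tv+dv'$, with $|v'|_t\le Ce^{O(\eta)t}|v|_t$. On $V_t$, the differential has norm $O(e^{-ct})$. Hence $|v|_t\le Ce^{O(\eta)t}\|\Pi\iota_tv\|$ for large $t$. Since $|\mu_j|\approx e^{-(a_j-b_j)t}$, it follows that for large $t$
\begin{equation}\label{nondeg}
 |\det Q(\Pi\alpha_i,\Pi\alpha_j)|\ge e^{-O(\eta)t}.
\end{equation}

Next put $Q_{ij}(t)=\int_M\iota_tf_i\wedge\iota_te_j$ and $m_{ij}=\frac12(a_i+b_i+a_j+b_j)$, so that $Q(\alpha_i,\alpha_j)=e^{-m_{ij}t}Q_{ij}$. By symmetry, and because $d(\iota f_i\wedge\iota e_j)=\iota f_i\wedge\iota f_j$,
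\begin{equation}\label{Q}
 |Q_{ij}|\le Ce^{(\min(b_i+a_j,\,a_i+b_j)+2\eta)t},\qquad|\partial_tQ_{ij}|\le Ce^{(b_i+b_j+2\eta)t}.
\end{equation}
If the two bars have different lengths, the first bound gives $Q(\alpha_i,\alpha_j)=O(e^{-ct})$. The same conclusion holds if $m_{ij}\ne0$: integrate the second bound from $0$ when $m_{ij}>0$, and from $\infty$ when $m_{ij}<0$. In the remaining case $(b_j,a_j)=(-a_i,-b_i)$, and the entry converges at the rate $e^{-ct}$.

Thus $Q(\Pi\alpha_i,\Pi\alpha_j)=Q^\infty_{ij}+O(e^{-ct})$, where $Q^\infty$ pairs each bar only with its mirror image. By \eqref{nondeg}, $Q^\infty$ is nondegenerate. So $\sum\operatorname{sgn}\mu_j$ is the signature of $Q^\infty$, and only the bars of the form $(-a,a)$ contribute to it.

On the other hand, the kernel of $\IH^{2l}_s\to H^{2l}(M;F)$ has a basis given by the bars with $b_j<0\le a_j$. Take $\chi(t)$ with compact support and equal to $1$ near $t=0$. Using the representatives $\iota f_j-d(\chi\,\iota e_j)$, we see that the intersection form has matrix $\lim_{t\to\infty}Q_{ij}(t)$. By \eqref{Q}, the bars with $a_j=0$ lie in its radical, and we discard them.

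On the bars with $b_j<0<a_j$, the matrix vanishes where $m_{ij}<0$ and agrees with $Q^\infty$ where $m_{ij}=0$. Multiply the $j$th basis vector by $\theta^{a_j+b_j}$ and let $\theta\to0$. The matrix converges to the restriction of $Q^\infty$ to these bars. This set of bars is invariant under reflection and contains all those of the form $(-a,a)$. So the restriction is nondegenerate and has the same signature as $Q^\infty$.
\end{proof}

\subsection{Asymptotics of determinants}

\begin{proof}[Proof of Corollary~\ref{det}]
Let $v_k$ be the $L^2$-covolume of a fixed basis of $H^k(M;F)$. For $n$ odd, $T\prod_kv_k^{(-1)^{k+1}}$ does not depend on the metrics \cite{BZ,Muller}. By the proof of Theorem~\ref{main}(2), $v_k\approx\prod\eps^{-b}$, where the product is over the unbounded bars of degree $k$. This gives the formula for $T$.

By Theorem~\ref{main}, the number of eigenvalues in $(0,1]$ is bounded, and those that do not come from bars are $\approx1$. A bounded bar of degree $k$ gives one eigenvalue in degree $k$ and one in degree $k-1$. Together they contribute $\approx\eps^{(-1)^k(b-a)}$ to $T$. Dividing by these contributions gives the formula for $T_{>1}$.

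For the last statement, the partitions of unity of \S\ref{s1} show that $F$ and $F'$ are isomorphic on all $g_\eps$-balls of some fixed radius. Write $e^{-\tau x^2}=\varphi_\tau(x)+\psi_\tau(x)$, with both terms even and the Fourier transform of $\varphi_\tau$ supported in a small fixed interval. This can be done with $|\psi_\tau(x)|\le C_{N'}\tau(1+|x|)^{-N'}$ for all $N'$ and all $\tau\le1$. By finite propagation speed, as in \cite{CGT}, the trace of $\varphi_\tau(\sqrt{\Delta_k})$ is the same for $F$ and $F'$. By Theorem~\ref{main}(3), the two heat traces therefore differ by $O(\tau)$ for $\tau\le1$, uniformly in $\eps$.

Up to a bounded error, the difference of the logarithms of the determinants is then the difference of the sums $-\sum_{\lambda>0}\int_1^\infty e^{-\tau\lambda}\,d\tau/\tau$. By Theorem~\ref{main}, the sum for $F$ equals
\[
 \sum_{0<\lambda\le1}\log\lambda+O(1)=2l_k(F)\log\eps+O(\log|\log\eps|),
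\]
and similarly for $F'$.
\end{proof}

\end{document}
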